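\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\mathfrak}\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Self-conformal measures and the Dirichlet--Minkowski theorem]
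{Translates of self-conformal measures on manifolds and the Dirichlet--Minkowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shah proved that the multiplicative form of Dirichlet's theorem cannot be improved, along any infinite set of parameters, at Lebesgue almost every point of a nondegenerate analytic curve. We prove this, and the underlying equidistribution theorem on arbitrary finite volume homogeneous spaces, for every irreducible self-similar or self-conformal measure on a smooth nondegenerate manifold. We exclude one case, a nonlinear system on the line with only one parameter tending to infinity, and there the statement can fail. We also answer Shah's question on Minkowski's theorem for systems in which all the linear forms vary.
\end{abstract}
\maketitle

\section{Introduction}

Let $\xi\in\R^k$ and let $N_1,\dots,N_k$ be positive integers. By Minkowski's theorem on linear forms, when $\mu=1$ each of the systems
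\begin{align}
|q_1\xi_1+\dots+q_k\xi_k-p|&\le\mu(N_1\cdots N_k)^{-1}, & |q_j|&\le\mu N_j\quad(1\le j\le k),\label{eq:D1}\\
|q\xi_j-p_j|&\le\mu N_j^{-1}\quad(1\le j\le k), & |q|&\le\mu N_1\cdots N_k\label{eq:D2}
\end{align}
has a nonzero integral solution. Given an infinite set $\cN\subset(\Z_+)^k$, we say that \emph{Dirichlet's theorem (DT) cannot be improved along $\cN$ for $\xi$} if for every $\mu<1$ there are infinitely many $(N_1,\dots,N_k)\in\cN$ for which neither system has one.

The subject goes back to Davenport and Schmidt \cite{DS}. Shah \cite{S2} showed that, for every $\cN$, DT cannot be improved at Lebesgue almost every point of an analytic curve lying in no affine hyperplane. Shah and Yang \cite{SY} extended this to nondegenerate $C^{2k}$ curves.

For fractal measures on manifolds, Kleinbock and Weiss \cite{KW} obtained results for small $\mu$. For fractals generated by affine maps of $\R^k$ itself, the full range $\mu<1$ is accessible. Simmons and Weiss \cite{SW} treated self-similar sets with equal weights, and Khalil, Luethi and Weiss \cite{KLW} treated carpets with general weights. Effective equidistribution theorems are due to B\'enard, He and Zhang \cite{BHZ} for equal weights, and to Aggarwal and Gorodnik \cite{AG} and Zhang \cite{Z} for product measures with general weights. Shao \cite{Sh} considered images of self-similar measures under maps $\R^k\to\R^k$. We know of no earlier result giving all $\mu<1$ for a singular measure on a general nondegenerate curve.

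Let $B\subset\R^d$ be a closed ball. Let $\psi_j$ ($j\in I$) be finitely many injective analytic conformal maps defined near $B$, with $\psi_j(B)\subset\operatorname{int}B$ and $0<\norm{D\psi_j}<1$ on $B$. For $\omega\in\Sigma=I^{\mathbb N}$ let $s(\omega)$ be the point $\bigcap_l\psi_{\omega_1}\cdots\psi_{\omega_l}(B)$. Let $\nu$ be the shift-invariant Gibbs measure of a H\"older potential on $\Sigma$, for instance a Bernoulli measure. We call $\sigma=s_*\nu$ \emph{self-conformal}, and \emph{self-similar} if the $\psi_j$ are similarities. No separation condition is imposed.

Throughout, $\sigma$ is assumed \emph{irreducible}: no nonzero analytic function on $B$ vanishes on $\supp\sigma$. For $d=1$ this says that $\sigma$ is not a point mass. For self-similar $\sigma$ it says that $\supp\sigma$ lies in no hyperplane.

Let $O\subset\R^d$ be open. We call $\varphi:O\to\R^k$ \emph{nondegenerate} if it is $C^\infty$ and its partial derivatives of positive order span $\R^k$ at each point, or if $d=1$, it is $C^{2k}$, and $\varphi',\dots,\varphi^{(2k)}$ span $\R^k$ at each point. An analytic map on a connected set is nondegenerate if its image lies in no hyperplane.

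\begin{theorem}\label{thm:DT}
Let $\varphi:O\to\R^k$ be nondegenerate and $\cN\subset(\Z_+)^k$ infinite. Suppose that $\sigma$ is self-similar, or that $d\ge2$, or that $k\ge2$ and the second largest coordinate is unbounded on $\cN$. Then for $\sigma$-almost every $s\in O$, DT cannot be improved along $\cN$ for $\varphi(s)$.
\end{theorem}

Lebesgue measure on an interval is self-similar, so this contains the theorems of \cite{S2,SY} quoted above. It applies equally to the middle thirds Cantor measure.

The case distinction cannot be dropped. Take $\psi_j(s)=1/(j+s)$ for $j=2,3$, and $\varphi(s)=(s,\dots,s^k)$. Every $s\in\supp\sigma$ is badly approximable, so by \cite{DS} DT can be improved for $\varphi(s)$ along $\{(N,1,\dots,1):N\ge1\}$. Yet Theorem~\ref{thm:DT} applies to this same measure as soon as two parameters grow.

\subsection{Equidistribution of the translated measures}
Let $n=k+1$ and $G=\SL(n,\R)$. For $\tau,\xi\in\R^k$ put
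\[
a_\tau=\diag(e^{\tau_1+\dots+\tau_k},e^{-\tau_1},\dots,e^{-\tau_k}),\qquad
u(\xi)=\begin{pmatrix}1&\xi\\0&I_k\end{pmatrix}.
\]
Consider a sequence $\tau_i\in\R^k$ with $\tau_{i,1}\ge\dots\ge\tau_{i,k}\ge0$, such that for some $m\ge1$ we have $\tau_{i,m}\to\infty$ and $\tau_{i,j}\to\tau_{0,j}<\infty$ for $j>m$. Put $\tau_{0,j}=0$ for $j\le m$, and
\[
Q=\left\{\begin{pmatrix}g&*\\0&I_{k-m}\end{pmatrix}:g\in\SL(m+1,\R)\right\}.
\]
Let $\Lambda$ be a lattice in a Lie group $L$, let $\rho:G\to L$ be a continuous homomorphism, and let $x_0\in L/\Lambda$. By Ratner's theorem $\overline{\rho(Q)x_0}$ is the support of a homogeneous probability measure $\mu_0$.

\begin{theorem}\label{thm:main}
Let $\varphi:O\to\R^k$ be nondegenerate. Suppose that $\sigma$ is self-similar, or $d\ge2$, or $m\ge2$. Then for every probability measure $\sigma'$ on $O$ that is absolutely continuous with respect to $\sigma$, and every bounded continuous $f$ on $L/\Lambda$,
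\[
\lim_{i\to\infty}\int f\bigl(\rho(a_{\tau_i}u(\varphi(s)))x_0\bigr)\,d\sigma'(s)=\int f(\rho(a_{\tau_0})x)\,d\mu_0(x).
\]
\end{theorem}

For Lebesgue measure on curves this is \cite[Theorem 1.2]{S2} and \cite[Theorem 1.1]{SY}. Unlike \cite{BHZ,AG,Z}, we obtain no rate of convergence.

\subsection{Minkowski's theorem with all forms varying}
For Lebesgue measure on a curve, part (b) below is proved in \cite[Theorem 1.7]{S2} under restrictions which make all rows but the first constant. It is asked there whether they can be removed. The answer is yes.

\begin{theorem}\label{thm:Mink}
Let $O$ be connected and let $\phi:O\to G$ be analytic, with rows $\phi_1,\dots,\phi_n$, such that $\phi_1(O)$ spans $\R^n$. Suppose that $\sigma$ is self-similar, or $d\ge2$, or $n\ge3$.
\begin{enumerate}
\item[(a)] If $m=k$, the conclusion of Theorem~\ref{thm:main} holds with $\phi(s)$ in place of $u(\varphi(s))$.
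\item[(b)] Let $\cN\subset(\R_+)^k$ be a set on which $\min_jN_j$ is unbounded. For $\sigma$-almost every $s\in O$ and every $\mu<1$ there are infinitely many $(N_1,\dots,N_k)\in\cN$ for which no $x\in\Z^n\smallsetminus\{0\}$ satisfies
\[
|\phi_1(s)x|\le\mu(N_1\cdots N_k)^{-1},\qquad|\phi_{j+1}(s)x|\le\mu N_j\quad(1\le j\le k).
\]
\end{enumerate}
\end{theorem}

\subsection{The method}
For Lebesgue measure, sliding the parameter shows that limit measures have unipotent invariance. A singular measure cannot be slid, and our main task is to replace this step. We follow many small copies of $\sigma$ at once, and match them in pairs at the moment they come close. An energy maximization shows that the two halves of the matching have the same distribution, so the displacement between them preserves that distribution.

Extracting invariance from the drift of nearby points is an idea of Ratner \cite{R1} and, for random walks, of Benoist and Quint \cite{BQ1}. The energy argument is of the kind used for Szemer\'edi's regularity lemma. Section~\ref{sec:nondiv} adapts the methods of Dani, Kleinbock and Margulis \cite{DM,KM}. The Lebesgue theorems of \cite{S2,SY} are an input: they show that the translated manifolds become dense.

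\section{Deduction of the Diophantine statements}

For $\mu<1$ let $K_\mu$ be the nonempty open set of unimodular lattices in $\R^n$ with no nonzero vector of supremum norm at most $\mu$. It suffices to treat countably many $\mu$, so we fix one.

\begin{proof}[Proof of Theorem~\ref{thm:DT}]
After permuting coordinates, choose a sequence in $\cN$ whose logarithms $\tau_i$ are as above, with $m\ge2$ under the third hypothesis. Take $L=G\times G$, $\rho(g)=(g,{}^tg^{-1})$ and $x_0=(\Z^n,\Z^n)$. The systems \eqref{eq:D1} and \eqref{eq:D2} with $N_j=e^{\tau_j}$ are both insoluble exactly when $\rho(a_\tau u(\xi))x_0\in K_\mu\times K_\mu$.

For $\tau=\tau_0$ the $N_j$ are integers, and both systems are insoluble for $\xi_j=(N_1\cdots N_j)^{-1}$. Indeed, \eqref{eq:D1} forces $\sum q_j\xi_j=p$, whence $q_k=0,\dots,q_1=0$ in turn. Similarly \eqref{eq:D2} forces $q=p_jN_1\cdots N_j$ for $j=1,\dots,k$ in turn, whence $q=0$. As $u(\xi)\in Q$, the limit measure in Theorem~\ref{thm:main} gives positive mass to $K_\mu\times K_\mu$.

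Let $E$ be the set of $s$ with $\rho(a_{\tau_i}u(\varphi(s)))x_0\notin K_\mu\times K_\mu$ for all $i\ge i_0$. If $\sigma(E)>0$, then $\sigma'=\sigma|_E/\sigma(E)$ contradicts Theorem~\ref{thm:main}.
\end{proof}

Part (b) of Theorem~\ref{thm:Mink} follows from (a) in the same way, with $L=G$ and the set $K_\mu$.

\section{Regular functions and a general equidistribution statement}

We say that a parameter tends to its limit \emph{slowly} if it does so slowly enough for countably many limit relations, each valid for fixed values of the parameter, to persist. The symbols $\ll$ and $\asymp$ denote inequalities up to constant factors.

\subsection{Words and regular functions}
We centre $B$ at $0$. For a finite word $w$ put $\psi_w=\psi_{w_1}\cdots\psi_{w_l}$, $B_w=\psi_w(B)$ and $\kappa_w=\max_B\norm{D\psi_w}$. Let $[w]\subset\Sigma$ be its cylinder, let $\nu^w$ be the conditional law under $\nu$ of the letters following the prefix $w$, and put $\sigma^w=s_*\nu^w$. Gibbs measures satisfy (see \cite{Bo})
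\begin{equation}\label{eq:gibbs}
C^{-1}\nu\le\nu^w\le C\nu,\qquad\sup_v\norm{\nu^{vw}-\nu^w}\to0\quad\text{as }|w|\to\infty .
\end{equation}
For $0<\delta<1$ let $\cW(\delta)$ be the set of minimal words with $\kappa_w\le\delta$. Their cylinders partition $\Sigma$.

Fix a small convex neighbourhood $\Omega$ of $B$ in $\mathbb C^d$ which each $\psi_j$ contracts holomorphically into a compact subset of $\Omega$. The chain rule and conformality give the usual distortion bounds: $\norm{D\psi_w}\asymp\kappa_w$ on $B$, $\norm{D\psi_w}\ll\kappa_w$ on $\Omega$, and $\kappa_{vw}\asymp\kappa_v\kappa_w$. So $B_w$ contains a ball of radius $\gg\kappa_w$ about each point of $\psi_w(\{0\}\cup\supp\sigma)$. The maps
\[
\chi_w=D\psi_w(0)^{-1}(\psi_w-\psi_w(0))
\]
are uniformly bounded on $\Omega$. Their closure $\cX$ is a compact family of conformal maps, and for $\chi\in\cX$ the map $\chi\psi_w$ is a member of $\cX$ followed by a similarity. Taylor's formula for $\chi_v$ gives
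\begin{equation}\label{eq:chi}
\sup_\Omega|\chi_{vw}-\chi_w|\ll\kappa_w .
\end{equation}
Hence $\chi_{\bar w}\in\cX$ is also defined for left-infinite words $\bar w$.

For a function or $1$-form $F$ on $B$ put $\norm F_w=\sup_B|\psi_w^*F|$. We call a real-valued $F$ \emph{$C$-regular} if it extends holomorphically to $\Omega$ and $\sup_\Omega|\psi_w^*F|\le C\norm F_w$ for all $w$. A vector-valued $F$ is $C$-regular if its composition with every linear functional is. Polynomials of bounded degree in a map $\chi\in\cX$ are regular with a uniform constant.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(a)] Given $C$, there are $c,C',\alpha>0$ such that every $C$-regular $F$ with values in a normed space satisfies, for all words $w$, letters $j$ and $\eps>0$,
\[
\norm F_{wj}\ge c\norm F_w,\qquad\sigma\{|\psi_w^*F|<\eps\norm F_w\}\le C'\eps^\alpha .
\]
\item[(b)] Every $C^1$ hypersurface is $\sigma$-null. Hence so is the set of zeros of finite order of a smooth function.
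\item[(c)] Let $\mathcal E$ be an $N$-dimensional space of analytic functions on a connected open set containing $s(\omega)$. There is $C$ such that, for all long prefixes $w$ of $\omega$, the pullback $\psi_w^*F$ is $C$-regular for every $F\in\mathcal E$ and every $1$-form $F$ with coefficients in $\mathcal E$. For $\nu$-almost every such $\omega$, the constant $C$ depends only on $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Composing with a norming functional, we may assume $F$ real. By Montel's theorem the $\psi_w^*F/\norm F_w$ lie in a compact family of nonzero analytic functions or forms. No member vanishes identically on $B_j$ or on $\supp\sigma$. This gives the first inequality. It also gives $l$ and $c'>0$ such that, for all $F$ and $w$, we have $|\psi_w^*F|\ge c'\norm F_w$ on $B_v$ for some word $v$ of length $l$. Any such continuation has conditional probability at least some $p>0$. Using this in $t$ successive blocks of $l$ letters, we get $|\psi_w^*F|\ge c'c^{lt}\norm F_w$ outside a set of measure $(1-p)^t$.

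(b) Let $S$ be a compact piece of a hypersurface. As $|w|\to\infty$, the set $B\cap\psi_w^{-1}S$ lies in $\{|h\circ\chi_w|\le o(1)\}$ for an affine function $h$ with unit gradient. By (a) and \eqref{eq:gibbs}, $\sigma^w(\psi_w^{-1}S)\to0$ uniformly, so $\sigma(S)=0$. (For similarities this uses (a) only for affine functions, which justifies the description of irreducibility in the introduction.)

(c) Choose $l$ such that the $l$-jet is injective on $\mathcal E$ at $s(\omega)$, and hence nearby. Outside the zero set of a nonzero generalized Wronskian, which is null by (b), we can take $l=N$. For $F$ in the unit sphere of $\mathcal E$, the Taylor polynomial of degree $l$ at $\psi_w(0)$ has supremum $\gg\kappa_w^l$ on $B_w$, while the remainder is $O(\kappa_w^{l+1})$ on $\psi_w(\Omega)$. The same holds for all extensions of $w$. So for long $w$ the regularity constant is controlled by that of polynomials of degree $l$. For forms, use the distortion bounds as well.
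\end{proof}

\begin{lemma}\label{lem:cover}
Let $\mathcal F$ be a family of $C$-regular maps from $B$ to a normed space, all with $\norm F_\emptyset>1$, and let $\eps<1$. Call a word $w$ \emph{isolating} if some $F\in\mathcal F$ has $\norm F_w\le\eps$, while $\norm{F'}_w>1$ for all $F'\ne\pm F$ in $\mathcal F$. Then the union of the isolating cylinders has $\nu$-measure $O_C(\eps^\alpha)$.
\end{lemma}

\begin{proof}
For such $w$ and $F$, let $v$ be the shortest prefix of $w$ with $\norm F_v\le1$. It is nonempty, so $\norm F_v\ge c$. Let $(w',F',v')$ be another such triple, with $v'$ a prefix of $v$. Then $\norm{F'}_w\le1$, so $F'=\pm F$ and $v'=v$. Thus the distinct cylinders $[v]$ are disjoint, and each determines $\pm F$. Apply Lemma~\ref{lem:reg}(a) in each of them.
\end{proof}

\subsection{The general statement}\label{ss:setup}
Until the end of \S\ref{sec:ratner}, $L$ is connected with Lie algebra $\la l$, and $\mu_L$ is the invariant probability measure on $X=L/\Lambda$. We fix a right-invariant metric on $L$. For a map $\Theta$ into $L$ we write $\dot\Theta=d\Theta\,\Theta^{-1}$.

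Fix a homomorphism $\iota:\SL(d'+1,\R)\to L$, with image $S$. Put $u_t=\iota(u(t))$ for $t\in\R^{d'}$ and $U=\{u_t\}$. Let $b_R$ be the image of the positive diagonal matrix that dilates $t$ by $R$, so that $b_Ru_tb_R^{-1}=u_{Rt}$. \emph{We assume that $U$ acts ergodically on $X$}, and identify its Lie algebra $\la u$ with $\R^{d'}$ (unless $X$ is a point). Let $X^\circ$ be the set of points with dense $U$-orbit.

Fix a linear surjection $Y:\R^d\to\R^{d'}$. We consider words $w_i$ and analytic maps $\Theta_i:B_{w_i}\to L$, subject to the following conditions.
\begin{enumerate}
\item[(R)] The matrix coefficients of the $\Theta_i\circ\psi_{w_i}$ on $\bigwedge\la l$ are $C$-regular for a fixed $C$.
\item[(T)] There are $\ell_i>0$ with $\ell_i/\kappa_{w_i}\to0$ and $\sup_{B_{w_i}}\norm{\ell_i\dot\Theta_i-Y}\to0$.
\item[(E)] If $V$ is a quotient of the $L$-module $\bigwedge\la l$, and $\Delta\subset V$ is closed, discrete, $\Lambda$-invariant and contains no $L$-fixed vector, then $\inf_{p\in\Delta}\sup_{s\in B_{w_i}}\norm{\Theta_i(s)p}\to\infty$.
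\end{enumerate}
Let $\lambda_i$ be the law of $\Theta_i(s(\omega))\Lambda$ under $\nu$ conditioned on $[w_i]$.

\begin{theorem}\label{thm:gen}
Assume {\rm(R)}, {\rm(T)} and {\rm(E)}. Suppose that $\sigma$ is self-similar, or $d\ge2$, or $d=1$ and $\iota$ extends from the upper left $\SL(2,\R)$ to $\SL(3,\R)$. Then $\lambda_i\to\mu_L$.
\end{theorem}

\begin{lemma}\label{lem:fixed}
Let $p$ be a vector in a representation of $L$, with $\Lambda p$ closed and discrete. If $gp$ is fixed by a subgroup under which $g\Lambda$ has a dense orbit, then $p$ is fixed by $L$.
\end{lemma}

\begin{proof}
The set $\{h\Lambda:h^{-1}gp\in\Lambda p\}$ is closed and contains that orbit, so it is $X$. As $L$ is connected, $h^{-1}gp$ is constant.
\end{proof}

\begin{lemma}\label{lem:dense}
Assume {\rm(R)} and {\rm(T)}. If $\Theta_i(s_i)\Lambda\to g\Lambda\in X^\circ$ for some $s_i\in B_{w_i}$, then {\rm(E)} holds.
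\end{lemma}

\begin{proof}
Suppose that $\Theta_ip_i$ is uniformly bounded along a subsequence, with $p_i\in\Delta$. By discreteness we may assume that $\Theta_i(s_i)p_i\to gp$ with $p\in\Delta$. By (R) and Cauchy's estimate, the derivative $\dot\Theta_i\cdot\Theta_ip_i$ is $O(1/\kappa_{w_i})$. Multiplying by $\ell_i$ gives $\la u\cdot gp=0$, contrary to Lemma~\ref{lem:fixed}.
\end{proof}

\section{Nondivergence and avoidance of singular sets}\label{sec:nondiv}

A \emph{simple factor} of $X$ is a space $X'=L'/\Lambda'$, where $L'$ is a nontrivial centre-free semisimple quotient of $L$ without compact factors, and the image $\Lambda'$ of $\Lambda$ is an irreducible lattice. We recall the standard structure theory (\cite{M,GR}; see \cite{S1,BQ2} for the same reduction). There are finitely many simple factors, and the map from $X$ to their product is proper. There is at least one if $L$ is not amenable, hence in our setting whenever $\dim L>0$. If $L'$ has rank at least two, $\Lambda'$ is arithmetic. If $X'$ is not compact, one of the following holds.
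\begin{enumerate}
\item[(i)] $\Ad\Lambda'$ preserves a lattice $\la l'_\Z\subset\la l'$, and $g\Lambda'\mapsto(\Ad g)\la l'_\Z$ is a proper map to the space of lattices.
\item[(ii)] $L'$ has rank one. There is a closed discrete $\Lambda'$-invariant set $\Delta\subset\bigwedge\la l'$ without fixed vectors, such that each $g\Delta$ has at most one pair $\pm v$ in the closed unit ball, and the sets $\{g\Lambda':\min_{p\in\Delta}\norm{gp}\ge\eps\}$ are compact.
\end{enumerate}

Let $\cH$ be the set of closed connected subgroups $H$ of $L$ such that $H\cap\Lambda$ is a lattice in $H$, and the $\Ad$-unipotent one-parameter subgroups of $L$ lying in $H$ generate a group acting ergodically on $H\Lambda/\Lambda$. Let $W$ be any group generated by $\Ad$-unipotent one-parameter subgroups. By Ratner's theorems \cite{R1,R2}, $\cH$ is countable and every $W$-ergodic probability measure on $X$ is homogeneous. Moreover, for each $g$ there is a smallest $H=H(W,g)\in\cH$ containing $g^{-1}Wg$, and $W$ acts ergodically on $\overline{Wg\Lambda/\Lambda}=gH\Lambda/\Lambda$.

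Let $\pm p_H\in\bigwedge^{\dim H}\la h$ be the volume element giving $H\cap\Lambda$ covolume one. Then $\gamma p_H=\pm p_{\gamma H\gamma^{-1}}$ for $\gamma\in\Lambda$, and $\Lambda p_H$ is closed and discrete \cite[Theorem 3.4]{DM}.

\begin{proposition}\label{prop:generic}
Under {\rm(R)} and {\rm(E)}, the sequence $\lambda_i$ is tight, and every limit $\lambda$ satisfies $\lambda(X^\circ)=1$. Only countably many sets $\Delta$, depending on $X$ alone, are needed in {\rm(E)}.
\end{proposition}

\begin{proof}
It suffices to prove tightness in each simple factor. In case (ii), apply Lemma~\ref{lem:cover} to the maps $(\Theta_i\circ\psi_{w_i})p$, $p\in\Delta$. Their suprema exceed $1$ for large $i$, by (E). If one of them has norm less than $\eps$ at $s(\omega)$, then a long prefix of $\omega$ is isolating. So this has probability $O(\eps^\alpha)$.

In case (i) we use quantitative nondivergence \cite{KM}, in the form of \cite[Theorem 2.2]{K}. It concerns a continuous family of unimodular lattices parametrized by a Besicovitch space with a Federer measure. If the covolumes of all primitive subgroups are $(C,\alpha)$-good functions with suprema bounded below, then a nonzero vector shorter than $\eps$ occurs with probability $O(\eps^\alpha)$. We take the ultrametric space $\Sigma$, whose balls are the cylinders, with the uniformly Federer measures $\nu^{w_i}$. Goodness is Lemma~\ref{lem:reg}(a). The same lemma makes suprema over $B$ and over $\supp\sigma$ comparable. So (E) bounds them below for the vectors of $\bigwedge\la l'_\Z$ that are not fixed, and the fixed ones have constant norm.

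The complement of $X^\circ$ is the union of the Borel sets $X_H=\{g\Lambda:H(U,g)=H\}$, $H\ne L$. Fix $H\neq L$ with $X_H\ne\emptyset$. By ergodicity $H$ is not normal, so (E) applies to $\Lambda p_H$. Let $\mathcal A=\{v:v\wedge\la u=0\}$, and call the vectors in $g\Lambda p_H$ the representatives of $g\Lambda$. If $H(U,g)=H$ and $g\gamma p_H\in\mathcal A$, then $\gamma H\gamma^{-1}\supset g^{-1}Ug$, so $\gamma H\gamma^{-1}=H$. Thus a point of $X_H$ has exactly one representative in $\mathcal A$, up to sign.

Let $K\subset X_H$ be a compact set on which this representative has norm less than $M$. Given $\eps\in(0,1)$, put $|v|=\max\{\eps\norm v/M,\operatorname{dist}(v,\mathcal A)/\beta\}$. By discreteness and compactness, for small $\beta$ there is an open $K'\supset K$ whose points have, up to sign, exactly one representative with $|v|\le1$, and this one has $|v|<\eps$. As in case (ii), Lemma~\ref{lem:cover} gives $\lambda_i(K')\ll\eps^\alpha$ for large $i$. So $\lambda(K)=0$, and therefore $\lambda(X_H)=0$.
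\end{proof}

\section{Dynamics of the linear actions}

For a representation $V$ of $\SL(d'+1,\R)$, let $V^{\le0}$ and $V^{<0}$ be the sums of the nonpositive and of the negative weight spaces of $b_R$. Let $\pi_0$ be the projection to the zero weight space. The first lemma is well known; compare \cite[\S5]{S1}.

\begin{lemma}\label{lem:epi}
If $u_tv\in V^{\le0}$ for all $t$ in a nonempty open set, then $v$ is fixed by $\SL(d'+1,\R)$.
\end{lemma}

\begin{proof}
We may assume that $V$ has no nonzero fixed vector. If $v\ne0$, the span of $Uv$ lies in $V^{\le0}$ and contains a nonzero $U$-fixed vector. Its weights for the coroots $E_{11}-E_{jj}$ are nonnegative. The sum of these coroots generates $b_R$, so the weights vanish. The vector is then fixed by the corresponding copies of $\SL(2,\R)$, which generate the group. This is a contradiction.
\end{proof}

In the next lemma $S$ acts on $V=\End(\la l)$ by conjugation.

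\begin{lemma}\label{lem:link}
Let $R_i\to\infty$. Let $A_i,A_i':B\to\R^{d'}$ be such that $A_i/R_i$ and $A_i'/R_i$ converge uniformly to submersions $A$ and $A'$. Let $P_i(r)=u_{A_i'(r)}g_iu_{-A_i(r)}$, and suppose that $\Ad P_i$ is uniformly bounded on $B$.
\begin{enumerate}
\item[(a)] The sequence $M_i=\Ad(b_{R_i}^{-1}g_ib_{R_i})$ is bounded. If $M_i\to M$, then $F(r)=\Ad(u_{A'(r)})M\Ad(u_{-A(r)})$ lies in $V^{\le0}$, and $\pi_0\Ad P_i\to\pi_0F$ uniformly.
\item[(b)] If $A=A'$ and $P_i(r_i)\to1$ for some $r_i$, then every limit of values of the $P_i$ is $\Ad$-unipotent.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of positive weight of $\Ad(b_{R_i}^{-1}P_ib_{R_i})$ tend to $0$, and its component of weight zero is $\pi_0\Ad P_i$. So in (a) only boundedness needs proof. If it fails, a limit $M\ne0$ of $M_i/\norm{M_i}$ has $F(B)\subset V^{<0}$. Changing $M$, we may assume $A(0)=A'(0)=0$. Conjugate $F(r/T)$ by $b_T$, normalize, and let $T\to\infty$. This gives $M'\ne0$ with the same property for the linear maps $DA(0)$ and $DA'(0)$.

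Restrict $r$ to a $d'$-dimensional subspace on which both are bijective. They then come from conjugation by elements $c,c'\in\diag(1,\GL(d',\R))$. Apply Lemma~\ref{lem:epi} to the action
\[
g\cdot M'=\Ad\iota(c'gc'^{-1})\,M'\Ad\iota(cgc^{-1})^{-1},
\]
which has the same weight spaces. It shows that $M'$ has weight zero, whereas $M'\in V^{<0}$. This proves (a).

In (b), Lemma~\ref{lem:epi} shows that $M$ is fixed. So $F\equiv M=\lim\pi_0\Ad P_i(r_i)=1$. Thus the values of $\Ad P_i$ are conjugate to matrices tending to $1$.
\end{proof}

The last result of this section is needed only for Theorem~\ref{thm:Mink}. Its proof uses a balanced metric in the manner of Kempf and Ness \cite{KN} and Totaro \cite{T}. Geometric invariant theory was applied to translates of curves by Yang \cite{Y}.

\begin{proposition}\label{prop:basic}
Let $\phi$ be as in Theorem~\ref{thm:Mink} and $m=k$. Let $V$ be a representation of $G$ without nonzero fixed vectors. For every compact $B'\subset O$ with nonempty interior,
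\[
\inf_{\norm v=1}\ \sup_{s\in B'}\norm{a_{\tau_i}\phi(s)v}\to\infty .
\]
\end{proposition}

\begin{proof}
Otherwise we find a subsequence and $v\ne0$ such that all weights occurring in the vectors $\phi(s)v$, $s\in O$, are bounded above on $\{\tau_i\}$. A polyhedron lies within bounded distance of its recession cone. Since $\tau_{i,k}\to\infty$, there is therefore a traceless $D=\diag(\delta_1,\dots,\delta_n)$ with $\delta_1>0>\delta_2\ge\dots\ge\delta_n$ on which all these weights are nonpositive.

Choose $N$ with $N|\delta_2|>(n-1)(\delta_1+|\delta_2|)$; then $N>2(n-1)$. By analyticity there are $s_1,\dots,s_N$ such that any $n$ of the $\phi_1(s_j)$ are independent. For $g\in G$ write $\phi(s_j)g^{-1}=t_jk_j$, with $t_j$ lower triangular with positive diagonal and $k_j$ orthogonal. Put
\[
\beta(g)=\sum_{j,l}\delta_l\log(t_j)_{ll}.
\]
Let $x=\log\norm{g^{-1}}+C$, with $C$ so large that all $\eps_{jl}=x-\log(t_j)_{ll}$ are nonnegative. Then $\sum_l\eps_{jl}=nx$. Also $(t_j)_{11}=\norm{\phi_1(s_j)g^{-1}}$, so $\eps_{j1}=O(1)$ for all but $n-1$ indices $j$. Hence
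\[
\beta(g)=-\sum_{j,l}\delta_l\eps_{jl}\ge N|\delta_2|nx-(\delta_1+|\delta_2|)\bigl((n-1)nx+O(1)\bigr).
\]
So $\beta$ is proper, and has a minimum at some $g$. Put $D_j=k_j^{-1}Dk_j$. The derivative of $\beta(\exp(\eps Z)g)$ at $\eps=0$ is $-\sum_j\operatorname{tr}(D_jZ)$, so $\sum_jD_j=0$.

Lower triangular matrices preserve the sum of the nonpositive eigenspaces of $D$ on $V$. So $gv$ lies in the corresponding sum for each $D_j$. For an inner product making symmetric matrices self-adjoint, the numbers $\langle D_jgv,gv\rangle$ are nonpositive and add up to $0$. Hence $gv$ is annihilated by the Lie algebra $\la m$ generated by the $D_j$.

This algebra is closed under transposition. The top eigenspace of $D_j$ on $\R^n$ is the line spanned by the transpose of $\phi_1(s_j)g^{-1}$. Given an $\la m$-invariant subspace, each of these lines lies in it or in its orthogonal complement. As $N>2(n-1)$, $\la m$ acts irreducibly on $\R^n$.

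After an orthogonal conjugation, $D\in\la m$. The eigenvalues of $\ad D$ exceed $\delta_1$ on the off-diagonal part of the first row, are less than $-\delta_1$ on that of the first column, and lie in $(-\delta_1,\delta_1)$ elsewhere. So $\la m$ splits accordingly as $\la m^+\oplus\la m^-\oplus\la m^0$. The space $\R e_1+\la m^-e_1$ is invariant, hence equal to $\R^n$. Thus $\la m^-$ is the whole column and $\la m^+$ is the whole row. They generate $\la{sl}(n,\R)$, so $v$ is fixed, a contradiction.
\end{proof}

\section{Producing unipotent invariance}

\subsection{Clouds}
We keep the setting of \S\ref{ss:setup}, with $\dim L>0$. A \emph{plaque} is a pair $\zeta=(A,y)$, where $y\in X$ and $A=YJ\chi$, with $\chi\in\cX$ and $J$ a linear similarity of $\R^d$. Its \emph{scale} is $\norm J$. We regard it as the map $\zeta(r)=u_{A(r)}y$ on $B$. Then $\zeta\psi_w$ is a plaque of scale $\asymp\norm J\kappa_w$.

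A \emph{link} from $\zeta$ to $\zeta'=(A',y')$ is a map
\begin{equation}\label{eq:link}
P(r)=u_{A'(r)}\,g\,u_{-A(r)}
\end{equation}
with $gy=y'$. Thus $\zeta'(r)=P(r)\zeta(r)$, and the links from $\zeta\psi_w$ to $\zeta'\psi_w$ are the maps $P\psi_w$. Write $\zeta\sim_D\zeta'$ if the images of the two plaques in some simple factor have a link with $\norm{\Ad P}_\emptyset\le D$.

Fix a constant $C_0$. A \emph{cloud} is a finitely supported probability measure $\Pi$ on plaques, together with a word $z$, its \emph{history}. We require that $\Ad P$ and $\dot P$ be $C_0$-regular for every map \eqref{eq:link} formed from two plaques of $\Pi$ and any $g\in L$. Let $R(\Pi)$ be the least scale of its plaques, and put $c_D(\Pi)=\Pi\otimes\Pi\{\zeta\sim_D\zeta'\}$. Let $\Pi(r)$ be the law of $\zeta(r)$ when $\zeta$ has law $\Pi$.

We consider random clouds taking finitely many values. Given the cloud, $r$ is always drawn from $\sigma^z$, so $\Pi(r)$ is a random measure on $X$. Fix a probability measure $\lambda$ with $\lambda(X^\circ)=1$. A sequence of random clouds $\Pi_i$ is \emph{admissible} if
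\begin{enumerate}
\item[(A1)] $R(\Pi_i)\to\infty$ and $\sup_B\norm{DA-DA'}/R(\Pi_i)\to0$, uniformly over the values of $\Pi_i$ and over pairs of their plaques;
\item[(A2)] $\E\,c_D(\Pi_i)\to0$ for every $D$;
\item[(A3)] $\E\,\Pi_i(r)\to\lambda$.
\end{enumerate}

We use two operations. To \emph{split} $\Pi$, write it as a sum of measures, choose a summand with probability equal to its mass, and normalize it. To \emph{advance} $\Pi$ to a level $T<R(\Pi)$, choose $w\in\cW(T/R(\Pi))$ with probability $\nu^z[w]$, and replace each $\zeta$ by $\zeta\psi_w$ and $z$ by $zw$. Advancing does not change the law of $\Pi(r)$.

\begin{lemma}\label{lem:ops}
Admissibility is preserved by splitting into at most $J_i$ parts, where $J_i\to\infty$ slowly, and by advancing to any levels $T_i\to\infty$.
\end{lemma}

\begin{proof}
Only (A2) needs proof. A summand of mass $p$, with normalization $\Pi'$, satisfies $p\,c_D(\Pi')\le p\sqrt{c_D(\Pi')}\le\sqrt{c_D(\Pi)}$. This settles splitting.

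For advancing, work in one simple factor. Let $D'>D$, and let $K$ be a compact set of points with dense $U$-orbit. For every $D''$ there are $T_0$ and an open $K'\supset K$ such that, if $\gamma$ fixes a point of $K'$ and $\norm{\Ad(u_t\gamma u_{-t})}\le D''$ for $|t|\le T_0$, then $\gamma=1$. Indeed, otherwise discreteness gives in the limit some $\gamma\ne1$ which fixes a point of $K$ and has bounded conjugates under $U$. It commutes with $U$, and Lemma~\ref{lem:fixed} in $\End(\la l')$ makes it central, which is impossible.

Take plaques $\zeta\not\sim_{D'}\zeta'$ of $\Pi_i$, and let $\mathcal F$ consist of the maps $\Ad P/D'$ for all links $P$ between them in this factor. Let $w\in\cW(T_i/R(\Pi_i))$. Suppose that $\norm{\Ad P}_w\le D$ for some link, and that $\zeta(s)\in K'$ for some $s\in\psi_w(\supp\sigma)$. If also $\norm{\Ad P'}_w\le D'$, then $\gamma=P(s)^{-1}P'(s)$ fixes $\zeta(s)$, and
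\[
P(r)^{-1}P'(r)=u_{A(r)-A(s)}\,\gamma\,u_{A(s)-A(r)}
\]
is bounded on $B_w$ by some $D''$ depending only on $D'$. The set $A(B_w)-A(s)$ contains a ball about $0$ of radius $\gg T_i$. So $P'=P$ for large $i$, and $w$ is isolating with $\eps=D/D'$.

By Lemma~\ref{lem:cover}, (A2) for $D'$, and (A3), the probability that two advanced plaques are $D$-related in this factor has upper limit at most $O((D/D')^\alpha)+1-\lambda(K)$. This is arbitrarily small.
\end{proof}

\subsection{Matching}

\begin{lemma}\label{lem:match}
Let $\Pi_i$ be admissible and $\eta>0$. If $T_i\to\infty$ slowly, the clouds $\Pi_i'$ obtained by advancing to level $T_i$ carry random measures $m_i$ on triples $(\zeta,\zeta',P)$, with $P$ a link from $\zeta$ to $\zeta'$, such that:
\begin{enumerate}
\item[(a)] the sum of the first two marginals of $m_i$ is at most $\Pi_i'$, and $\E|m_i|\to1/2$;
\item[(b)] each $P$ is $\eta$-Lipschitz and stays within $\eta\diam B+1/T_i$ of $1$;
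\item[(c)] if the triple is drawn from $2m_i$, every limit law of $P(r)$ is carried by $\Ad$-unipotent elements different from $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $T\ge1$ and a value $\Pi$ of $\Pi_i$. Let $c$ be the constant of Lemma~\ref{lem:reg}(a) for $C_0$. Call a link $P$ \emph{ripe at the word $v$} if
\[
c\eta\le\norm{\dot P}_v\le\eta\quad\text{and}\quad\operatorname{dist}(P(B_v),1)<1/T .
\]
Descend the tree of words from the empty word to $\cW(T/R(\Pi))$, starting with the weights of $\Pi$. At the vertex $v$, as long as two plaques of positive remaining weight have a link ripe at $v$, give this triple the largest weight that can be subtracted from both, and subtract it. (If the plaques coincide, subtract it twice.) Each step exhausts a plaque, so the process stops. Let $m^v$ be the measure created at $v$; it does not depend on later letters. At a leaf $w$, let $m_i$ be the sum of the $m^v$ over the prefixes $v$ of $w$, with everything composed with $\psi_w$. Then (b) is clear.

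(a) Suppose that $\zeta,\zeta'$ both have weight left at the leaf $w$, and have a link with
\begin{equation}\label{eq:close}
\norm{\dot P}_w\le\eta,\qquad\operatorname{dist}(P(\psi_w0),1)<1/T .
\end{equation}
If the shortest prefix $v$ with $\norm{\dot P}_v\le\eta$ were nonempty, $P$ would have been ripe at $v$. So $\norm{\dot P}_\emptyset\le\eta$. Hence $\zeta\sim_D\zeta'$ for some $D$ depending only on $\eta$.

The plaques $\zeta\psi_w$ have scale $\asymp T$. By (A3), apart from expected weight $\eps$ they lie in a compact set of pairs $(A,y)$, in the $C^1$ topology, independent of $i$. Cut this set into $N=N(T,\eta,\eps)$ cells so small that two plaques in one cell have a link as in \eqref{eq:close}. By the Cauchy--Schwarz inequality, the weight left in these cells is at most $\sqrt{Nc_D(\Pi)}$. By (A2) the expected weight left tends to $0$ for fixed $T$, and hence for $T=T_i\to\infty$ slowly.

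(c) If $P$ is ripe at $v$, the plaques joined by $P\psi_v$ have scale $\gg T_i$. By (A1), Lemma~\ref{lem:link}(b) applies, so the limits are $\Ad$-unipotent.

By regularity, the maps $P\psi_v$ with $P$ ripe at $v$ have compact closure in $C^1(B,L)$. Each $F$ in the closure has $\dot F$ analytic and nonzero, so $\sigma(F^{-1}(1))=0$ by Lemma~\ref{lem:reg}(b). By compactness,
\[
\eps(\delta)=\sup_F\sigma\{r:\operatorname{dist}(F(r),1)\le\delta\}\to0\quad\text{as }\delta\to0 .
\]
Since $m^v$ does not depend on later letters, the event $\operatorname{dist}(P(r),1)<\delta$ has probability $\ll\eps(\delta)\,\E\sum_v\nu^z[v]\,|m^v|\le\eps(\delta)$. So no limit law has an atom at $1$.
\end{proof}

\subsection{Maximizing the energy}
Choose a dense sequence $f_j$ in the unit ball of $C_0(X)$, and put $\norm\theta_*^2=\sum_j2^{-j}\theta(f_j)^2$. This Hilbert norm metrizes the compact space of measures of mass at most one. The \emph{energy} of a random cloud is $\E\norm{\Pi(r)}_*^2$.

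Suppose that admissible sequences exist, and let $q$ be the supremum of the upper limits of their energies. By a diagonal argument there is an admissible sequence $\Pi_i$ with energy tending to $q$. We may assume that $\Pi_i(r)$ converges in law to a random measure $\theta$. As $\E\theta=\lambda$, it is almost surely a probability measure carried by $X^\circ$.

\begin{proposition}\label{prop:inv}
Almost surely, $\theta$ is invariant under a nontrivial $\Ad$-unipotent one-parameter subgroup.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:match}. By Lemma~\ref{lem:ops}, $\Pi_i'$ is admissible, and $\Pi_i'(r)$ has the same law as $\Pi_i(r)$. The links in $m_i$ lie in a fixed compact subset of $C(B,L)$. Cut it into a slowly increasing number of cells, with diameters tending to $0$. Split $\Pi_i'$ into the two marginals of the restriction of $m_i$ to each cell, and the unmatched rest.

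The resulting sequence $\Pi_i''$ is admissible. Given the advanced cloud, the matching and $r$, the conditional expectation of $\Pi_i''(r)$ is $\Pi_i'(r)$. So by the maximality of $q$,
\begin{equation}\label{eq:pyth}
\E\norm{\Pi_i''(r)-\Pi_i'(r)}_*^2=\E\norm{\Pi_i''(r)}_*^2-\E\norm{\Pi_i'(r)}_*^2\to0 .
\end{equation}

Now draw a triple from $2m_i$, whose expected mass tends to $1$, and put $g_i=P(r)$. Let $\theta_i^1,\theta_i^2$ be the two normalized marginals of its cell, evaluated at $r$. By \eqref{eq:pyth}, both differ from $\Pi_i'(r)$ by $o(1)$ in probability. As the cells are small, $\theta_i^2-g_i\theta_i^1\to0$. A joint limit in law of $(\Pi_i'(r),g_i)$ is therefore a pair $(\theta,g)$ with $g\theta=\theta$. Here $g\ne1$ is $\Ad$-unipotent and within $\eta\diam B$ of $1$.

Letting $\eta\to0$ along a sequence, we see that the closed group $\Stab(\theta)$ almost surely contains such elements arbitrarily near $1$. Their logarithms are $\ad$-nilpotent and lie in its Lie algebra.
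\end{proof}

\section{Ratner's theorem and the limit measure}\label{sec:ratner}

\begin{proposition}\label{prop:Q}
For every admissible sequence, $\Pi_i(r)\to\mu_L$ in probability. In particular $\lambda=\mu_L$.
\end{proposition}

\begin{proof}
We use induction on $\dim L$. It suffices to prove that the maximizer $\theta$ equals $\mu_L$ almost surely. For then $\lambda=\mu_L$ and $q=\norm{\mu_L}_*^2$, which forces $\E\norm{\Pi_i(r)-\mu_L}_*^2\to0$ for every admissible sequence.

Let $W_\theta\ne\{1\}$ be generated by all the $\Ad$-unipotent one-parameter subgroups preserving $\theta$. For $x=g\Lambda$ put
\[
p(\theta,x)=\pm gp_H,\qquad H=H(W_\theta,g).
\]
This does not depend on the choice of $g$, and $p(h\theta,hx)=hp(\theta,x)$ for $h\in L$. It is a Borel function, because for each $H$ the condition $g^{-1}W_\theta g\not\subset H$ defines a projection of a $\sigma$-compact set. Draw $x$ from $\theta$. We claim that $p=p(\theta,x)$ is almost surely fixed by $U$.

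Advance the maximizing sequence to a fixed level $T$. By (A1), the maps $A$ in one advanced cloud differ by $o(1)$. Passing to a limit, we can therefore realize $\theta$ as $u_{A(r)}\theta'$. Here $A=YJ\chi$ with $\norm J\asymp T$, and by \eqref{eq:gibbs} the conditional law of $r$ given $(A,\theta')$ is at most $C\sigma$. Then $p=\pm F(r)$, where $F=u_{A(\cdot)}p(\theta',x')$ and $x'$ is drawn from $\theta'$. The map $F$ is a polynomial of bounded degree in $\chi$. By Cauchy's estimate and Lemma~\ref{lem:reg}(a), with probability $1-O(\eps^\alpha)$ we have
\[
T\max_{Z\in\la u,\,\norm Z=1}\norm{Zp}\ll\norm{DF(r)}\ll\norm F_\emptyset\le\norm p/\eps .
\]
The law of $p$ does not depend on $T$. Letting $T\to\infty$ and then $\eps\to0$ proves the claim.

Since $x\in X^\circ$, Lemma~\ref{lem:fixed} shows that $H$ is normal. It is thus the smallest normal member of $\cH$ containing $W_\theta$, and depends only on $\theta$. Almost every $W_\theta$-ergodic component of $\theta$ is homogeneous, with support $\overline{W_\theta x}=Hx$. So $\theta$ is $H$-invariant, and $\dim H>0$.

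If $H\ne L$, the clouds project to an admissible sequence on $L/H\Lambda$, because the simple factors of that space are simple factors of $X$. There are only countably many $H$. So by induction $\theta$ almost surely projects to the invariant measure on $L/H\Lambda$. Being $H$-invariant, it equals $\mu_L$.
\end{proof}

It remains to build an admissible sequence. The next lemma will give (A2). It is the only place where the alternatives in Theorem~\ref{thm:gen} are used. We work in a simple factor, and omit the primes. Let $L^-$ be the parabolic subgroup $\{g:\Ad g\in\End(\la l)^{\le0}\}$.

\begin{lemma}\label{lem:few}
Assume one of the three alternatives of Theorem~\ref{thm:gen}. Let $(A,y)$ be a plaque in a simple factor, with $Uy$ dense, and let $D>0$. Say that $\gamma\in\Stab(y)$ \emph{joins} the words $v,v'\in\cW(\delta)$ if
\[
F(r)=u_{A\psi_{v'}(r)}\,\gamma\,u_{-A\psi_v(r)}
\]
lies in $L^-$ for all $r\in B$, and $\norm{\pi_0\Ad F(r)}\le D$ for some $r$. Then the sum of $\nu[v]\nu[v']$ over joined pairs tends to $0$ with $\delta$.
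\end{lemma}

\begin{proof}
The orbit $SL^-/L^-$ is a projective space $\mathbb P^{d'}$, with affine chart $t\mapsto u_{-t}L^-$. Let $N$ be its stabilizer in $L$. Each $\gamma\in N$ also preserves the complexified orbit, and so acts by some $\bar\gamma\in\PGL(d'+1,\R)$. By Lemma~\ref{lem:epi}, the kernel of this action is the centralizer $Z$ of $S$. So $\la n=\la s\oplus\la z$. The group $S$ is normal in $N$, because $\la s$ is the derived algebra of the centralizer of $\la z$ in $\la n$.

A joining element maps an open piece of $\mathbb P^{d'}$ into $\mathbb P^{d'}$. By Zariski density it lies in $N$, and
\begin{equation}\label{eq:join}
\bar\gamma\circ A\psi_v=A\psi_{v'} .
\end{equation}
Moreover $\pi_0\Ad F(r)$ is the adjoint of $\lim_{R\to\infty}b_RF(r)b_R^{-1}\in S\gamma$. So all joining elements, for all $\delta$, lie in $SK$ for one compact set $K\subset N$. In particular, only finitely many have $\bar\gamma$ in a given compact set.

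Given $\gamma$ and $v$, \eqref{eq:join} determines $A\psi_{v'}(0)$. The measure $A_*\sigma$ has no atoms, by Lemma~\ref{lem:reg}(b). So the pairs joined by a fixed finite set of elements have total weight tending to $0$. It therefore suffices to confine $\bar\gamma$ to a compact set, after discarding words of arbitrarily small total weight.

Give $\R^{d'}$ the quotient metric defined by $Y$. Locally, \eqref{eq:join} reads $\bar\gamma Y=Yf$, where $f=(J\chi\psi_{v'})(J\chi\psi_v)^{-1}$ is conformal. So on $A(B_v)$ the derivative of $\bar\gamma$ is a similarity of ratio $\norm{Df}\asymp1$, and the values of $\bar\gamma$ are bounded. Hence the affine maps $\bar\gamma$ that occur lie in a compact set.

If $\sigma$ is self-similar, $\bar\gamma$ is affine. The same holds if $d\ge2$. For otherwise the formula for the Jacobian of a projective map gives $\norm{Df}=|h|^{-(d'+1)/d'}$, with $h$ a nonconstant affine function on $\R^d$. But $\log\norm{Df}$ is harmonic when $d=2$, and by Liouville's theorem $\norm{Df}$ is constant or of the form $c|r-r_0|^{-2}$ when $d\ge3$.

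In the remaining case $d=d'=1$, and $L$ contains a local copy of $\SL(3,\R)$ containing $S$. So $\Stab(y)$ is arithmetic and $S$ is not normal in $L$. Let $\Gamma=\Stab(y)\cap N$, with image $\bar\Gamma\subset\PGL(2,\R)$. If $\bar\Gamma$ is not Zariski dense, it is relatively compact or preserves a set $E$ of one or two points of $\mathbb P^1$. In the second case discard the words for which $A\psi_v(0)$ is near $E$. A M\"obius map is determined continuously by its $1$-jet at one point and its value at another, so the remaining $\bar\gamma$ lie in a compact set.

Suppose finally that $\bar\Gamma$ is Zariski dense and that there are infinitely many joining elements. Up to finite index, $\Stab(y)$ is the projection of the group of integral points of a $\mathbb Q$-group whose real points have identity component $L\times L_c$, with $L_c$ compact. Let $M\subset N\times L_c$ be the Zariski closure of the lift of $\Gamma$; it is defined over $\mathbb Q$. The subspace $\la m\cap\la s$ is $\bar\Gamma$-invariant up to finite index, so it is $0$ or $\la s$. If it were $0$, the algebraic homomorphism $M\to(N/S)\times L_c$ would be proper, and $\Gamma\cap SK$ would be finite. So $S\subset M$.

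The stabilizer of a volume element of $\la m$ contains $U$. Its orbit through the base point is closed, because $\la m$ is rational. Since $Uy$ is dense, this stabilizer projects onto $L$. So the projection of $\la m$ is an ideal of $\la l$ lying between $\la s$ and $\la s\oplus\la z$. Then $\la s$ is an ideal of the semisimple algebra $\la l$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
By Proposition~\ref{prop:generic} we may assume that $\lambda_i\to\lambda$ with $\lambda(X^\circ)=1$. By Proposition~\ref{prop:Q} it suffices to construct an admissible sequence. Let $R_i\to\infty$ slowly. Draw $\omega$ from $\nu$ conditioned on $[w_i]$, and let $w=w_iw'$ be its prefix in $\cW(R_i\ell_i)$.

Let $\nu^-$ be the law of the past under the two-sided extension of $\nu$. Extend $w'$ to a left-infinite word $\bar w$, using $\nu^-$ conditioned on the suffix $w'$, independently of the later letters of $\omega$. We have $\kappa_{w'}\asymp R_i\ell_i/\kappa_{w_i}$, and a left-infinite word has only boundedly many suffixes with this property. So the law of $\bar w$ is at most $C\nu^-$, for all $i$. Define a random plaque $\zeta_i=(A_i,y_i)$, of scale $\asymp R_i$, by
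\[
A_i=\ell_i^{-1}\,Y\,D\psi_w(0)\,\chi_{\bar w},\qquad y_i=\Theta_i(\psi_w0)\Lambda .
\]
By (T) and \eqref{eq:chi}, $\Theta_i(\psi_wr)\Lambda=h_i(r)\zeta_i(r)$, where both $h_i$ and $b_{R_i}^{-1}h_ib_{R_i}$ tend to $1$ uniformly, since $R_i$ grows slowly. For the same reason Proposition~\ref{prop:generic} applies to the maps $b_{R_i}^{-1}\Theta_i$. So along a subsequence, $(A_i/R_i,\,b_{R_i}^{-1}y_i)$ converges in law to a random plaque $(A,y)$ with $y\in X^\circ$.

Fix $\delta$ and an integer $l$. Write $\omega=wvz\cdots$ with $v\in\cW(\delta)$ and $|z|=l$. Let $\Pi_{i,\delta}$ be the conditional law of $\zeta_i\psi_{vz}$ given $(w,\bar w,z)$, with history $z$. By \eqref{eq:gibbs}, it gives $v$ a weight $\ll\nu[v]$, and the law of $(\bar w,z)$ is dominated by a fixed multiple of $\nu^-\otimes\nu$.

Consider the maps \eqref{eq:link} formed from $\zeta_i\psi_v$ and $\zeta_i\psi_{v'}$. The coefficients of $\Ad P$ and $\dot P$ are polynomials of bounded degree in $\chi_{\bar w}\psi_v$, $\chi_{\bar w}\psi_{v'}$ and their first derivatives. These form a space of bounded dimension, which depends only on $(\bar w,v,v')$. So Lemma~\ref{lem:reg}(c) gives a constant $C_0$ independent of $\delta$, and an integer $l=l(\delta)\ge1/\delta$, such that for all $i$ the measure $\Pi_{i,\delta}$ is a cloud with probability at least $1-\delta$.

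Next we claim that
\begin{equation}\label{eq:diffuse}
\lim_{\delta\to0}\limsup_{i\to\infty}\E\,c_D(\Pi_{i,\delta})=0\quad\text{for every }D .
\end{equation}
By Skorokhod's theorem we may assume that the convergence to $(A,y)$ is almost sure. Suppose that $\zeta_i\psi_{vz}\sim_D\zeta_i\psi_{v'z}$ for infinitely many $i$, with $v,v',z$ and the simple factor fixed. The links have the form $u_{A_i\psi_{v'z}}\gamma_iu_{-A_i\psi_{vz}}$ with $\gamma_i\in\Stab(y_i)$. By Lemma~\ref{lem:link}(a), a subsequence of $b_{R_i}^{-1}\gamma_ib_{R_i}$ converges to some $\gamma\in\Stab(y)$. By the same lemma and analytic continuation from $B_z$ to $B$, this element joins $v$ and $v'$, with constant $\norm{\pi_0}D$. Now \eqref{eq:diffuse} follows from Fatou's lemma, Lemma~\ref{lem:few} and dominated convergence.

Let $\delta_i\to0$ slowly, and condition on $\Pi_{i,\delta_i}$ being a cloud. The scales tend to infinity, and (A2) holds by \eqref{eq:diffuse}. Condition (A3) holds because $\norm{\nu^{wvz}-\nu^z}\to0$. Passing to a large independent sample makes each random cloud finitely valued. Within one cloud the scales are comparable, so the maps $A/R(\Pi)$ lie in a fixed compact subset of $C^1(B,\R^{d'})$. Splitting along a slowly refining partition of this set, as in Lemma~\ref{lem:ops}, gives (A1).
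\end{proof}

\section{Proofs of the equidistribution theorems}

We may assume that $\tau_{i,j}=0$ for $j>m$, since this changes $a_{\tau_i}$ by a factor tending to $a_{\tau_0}$. Then $a_{\tau_i}\in Q$. Replace $L$ by the connected group whose orbit is $\overline{\rho(Q)x_0}$, and $\Lambda$ by the stabilizer of $x_0$. Now $\mu_0=\mu_L$, and $Q$ acts ergodically. By Moore's theorem and Mautner's lemma, so does every nontrivial connected unipotent subgroup of $\SL(m+1,\R)$. Put $t_i=(\tau_{i,1}+\dots+\tau_{i,k})/k$.

A curve $c$ in $\R^k$ is \emph{ordered regular} at $s$ if the leading principal minors of the matrix with rows $c'(s),\dots,c^{(k)}(s)$ are nonzero. The points $\rho(a_{\tau_i}u(c(s+\beta_i\eta)))x_0$, with $\eta$ uniformly distributed in any small interval about $0$, are known to equidistribute to $\mu_L$ in each of these cases:
\begin{enumerate}
\item[(1)] $c$ is analytic and lies in no hyperplane, and $\beta_i=1$ \cite[Theorem 1.2]{S2};
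\item[(2)] $c$ is a nondegenerate $C^{2k}$ curve with $c',\dots,c^{(2k)}$ spanning, $s$ lies outside a countable set, and $\beta_i=e^{-t_i}$ \cite[Theorem 1.3]{SY};
\item[(3)] $c$ is $C^\infty$ and ordered regular at $s$, and $\beta_i=e^{-t_i/2}$ \cite[Theorem 1.4]{SY}.
\end{enumerate}

\begin{lemma}\label{lem:curve}
Let $\varphi$ be $C^\infty$ and nondegenerate. For $\sigma$-almost every $s\in O$ there is a polynomial curve $\gamma$ with $\gamma(0)=s$, such that $\varphi\circ\gamma$ is ordered regular at $0$.
\end{lemma}

\begin{proof}
The product of the minors is a polynomial in $\gamma'(0),\dots,\gamma^{(k)}(0)$, whose coefficients are smooth functions of $\gamma(0)$. By Lemma~\ref{lem:reg}(b) it suffices to show that they are not all flat at any point $s$. Suppose the derivatives of $\varphi$ of order at most $l$ span at $s$. Take $\gamma(\eta)=s+(\eta^{n_1},\dots,\eta^{n_d})$, with $n_j=N+(l+1)^j$ and $N$ large. Distinct monomials of degree at most $l$ then give distinct powers of $\eta$, lower than those given by monomials of higher degree. So the Taylor series of the $(\varphi_j\circ\gamma)'$ are linearly independent. The product of their leading Wronskians is therefore not flat at $\eta=0$, as it would be if all the coefficients were flat.
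\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:Mink}(a)]
We choose $\beta_i\to0$ with $\beta_i\ge e^{-t_i}$, and let $w_i$ be the prefix of $\omega$ in $\cW(\beta_i)$. We show that, for almost every $\omega$ with $s=s(\omega)\in O$, the translates of $\nu$ conditioned on $[w_i]$ converge to $\mu_L$. This suffices, because the conditional expectations of $d\sigma'/d\sigma$ on these partitions converge in $L^1$. Once $\omega$ is fixed, we may pass to subsequences.

For analytic maps let $\beta_i\to0$ slowly, and in Theorem~\ref{thm:main} put $\phi=u\circ\varphi$. For a $C^{2k}$ curve take $\beta_i=e^{-t_i}$, and for a $C^\infty$ map take $\beta_i=e^{-t_i/2}$. In these two cases put $\phi=u\circ p$, where $p$ is the Taylor polynomial of $\varphi$ at $s$, of degree $2k$ or $4k$ respectively. The error on $B_{w_i}$ is $o(e^{-2kt_i})$. Conjugation by $a_{\tau_i}$ multiplies it by at most $e^{2kt_i}$, so it may be ignored.

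We apply Theorem~\ref{thm:gen} to $\Theta_i=\rho(a_{\tau_i}\phi)$. Condition (R) holds by Lemma~\ref{lem:reg}(c).

For (T), note that $\Ad a_{\tau_i}$ multiplies the $(1,j+1)$ entry of $\dot\phi$ by $e^{kt_i+\tau_{i,j}}$, and the other entries by at most $e^{kt_i}$. In Theorem~\ref{thm:main} take $\ell_i^{-1}=e^{kt_i+\tau_{i,1}}$. We have $d\varphi_1(s)\ne0$ for almost every $s$, by Lemma~\ref{lem:reg}(b). In Theorem~\ref{thm:Mink} let $\ell_i^{-1}$ be the largest of the $e^{kt_i+\tau_{i,j}}$ for which the $(1,j+1)$ entry is not identically zero. There is such an entry, since otherwise $\phi_1$ would stay on a line, and all such entries are nonzero at almost every $s$. In both cases $\ell_i/\kappa_{w_i}\to0$.

Along a subsequence, $\ell_i(\Ad a_{\tau_i})\dot\phi$ converges uniformly on $B_{w_i}$ to a nonzero linear map $Y$ into the Lie algebra of $u(\R^m)$. Let $d'$ be its rank. Conjugating the upper left $\SL(d'+1,\R)$ by an element of $\diag(1,\GL(m,\R))$, and applying $\rho$, gives a homomorphism $\iota$ for which (T) holds. The group $U$ is ergodic. If $d=1$ and $m\ge2$, then $\iota$ extends to $\SL(3,\R)$.

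For (E) in Theorem~\ref{thm:main}, it suffices by Lemma~\ref{lem:dense} that every nonempty open subset of $X$ meet $\Theta_i(B_{w_i})\Lambda$ for large $i$. For analytic $\varphi$ this holds for each fixed $B_w\subset O$, by Lemma~\ref{lem:curve} and (1), and hence when $\beta_i\to0$ slowly. In the other cases it follows from (2), or from Lemma~\ref{lem:curve} and (3), because $B_{w_i}$ contains a ball about $s$ of radius $\gg\beta_i$.

For (E) in Theorem~\ref{thm:Mink}, write $V=V^G\oplus V'$ as a $G$-module. As $\beta_i\to0$ slowly, Proposition~\ref{prop:basic} holds with $B_{w_i}$ in place of $B'$ for the nontrivial $G$-submodules of $\bigwedge\la l$ without fixed vectors, and hence for $V'$. Suppose that $\Theta_ip_i$ is uniformly bounded along a subsequence, with $p_i\in\Delta$. Then the $V^G$-components of the $p_i$ are bounded, and their $V'$-components tend to $0$. By discreteness some $p_i$ is fixed by $G$. By Lemma~\ref{lem:fixed} it is fixed by $L$, a contradiction.
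\end{proof}

\end{document}
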